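\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[BDF and Runge--Kutta schemes for maximal monotone equations]
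{Backward Differentiation Formula and Runge--Kutta schemes for evolution
equations with a maximal monotone term: the exact order of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Implicit time discretizations are analysed for equations of the form
$$u'+\cA u\ni f(t),$$
where $\cA$ is an arbitrary maximal monotone operator in a Hilbert space.
Solutions are in general only Lipschitz continuous, and the best rate known to
us for this class was the order $1/2$ of the implicit Euler scheme. We prove
that the second order Backward Differentiation Formula (BDF2) converges with
order $2/3$, with no further assumption on the solution. More generally, an
algebraically stable multistep or Runge--Kutta scheme satisfying the usual
solvability condition converges with order $p/(p+1)$, where $p$ is its order on
the scalar linear test equation. The constant depends on the scheme only, and
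the exponent is exact for every such scheme. It follows that $m$ resolvent
evaluations suffice for an error $O(m^{-1+\eta})$, for any $\eta>0$, whereas no
exponent larger than one is possible.
\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a real Hilbert space and let $\cA$ be a maximal monotone, possibly
multivalued, operator in $H$. We study the time discretization of
\begin{subequations}\label{eq:pb}
\begin{gather}
 u'(t)+\cA u(t)\ni f(t),\qquad t\in(0,T),\\
 u(0)=u_0 .
\end{gather}
\end{subequations}
Unless stated otherwise, $u_0\in D(\cA)$, and $f:[0,T]\to H$ is
right-continuous and of bounded variation. We put
\begin{equation}\label{eq:L}
 L:=\dist\big(f(0),\cA u_0\big)+\Var(f;[0,T]).
\end{equation}
Problem \eqref{eq:pb} has a unique solution, which is Lipschitz continuous
with constant $L$ \cite[Proposition 3.3]{Brezis}. One cannot expect more: $u'$
has a jump already for the sign graph on $\R$, and a skew-adjoint operator has
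no smoothing effect.

Many nonsmooth problems of hyperbolic or degenerate type have this form. One
example is the obstacle problem
$$\min(u_t+Bu-f,\ u)=0,$$
where $B$ is a linear maximal monotone operator in $L^2$ with positivity
preserving resolvents, such as transport by a smooth divergence-free field on
the torus (see \cite[Chapter II]{Brezis} for maximality). Other examples are
wave equations with dry friction, Bean's model of superconductivity
\cite{Yousept}, and Brenier's formulation of scalar conservation laws
\cite{Brenier}.

For the implicit Euler scheme with $N$ steps, the error bound $O(N^{-1/2})$
goes back to Crandall and Liggett \cite{CL}. Rulla \cite{Rulla} showed that it
is sharp in Hilbert spaces, and that it improves to $O(N^{-1})$ when $\cA$ is a
subdifferential; see also Nochetto, Savar\'e and Verdi \cite{NSV}. For schemes
of higher order, the theory of B-convergence \cite{FSU,HW} and its
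infinite-dimensional versions by Hansen \cite{HansenRK,HansenMS} require bounds
on higher derivatives of $u$. Without such bounds, Emmrich \cite{Emmrich} and
Emmrich and Thalhammer \cite{ET} proved convergence, with no rate, for coercive
operators. Matthes and Plazotta \cite{MP} obtained the order $1/2$ for BDF2
applied to gradient flows in metric spaces. For one-dimensional parabolic
obstacle problems, Bokanowski and Debrabant \cite{BD} proved an error estimate
for BDF2 when the solution is piecewise smooth.

When $\cA$ is linear and $f=0$, much more is known. An A-stable rational
approximation of order $p$ then converges with order $p/(p+1)$ on $D(\cA)$, by
von Neumann's inequality; see Brenner and Thom\'ee \cite{BT} for the theory in
Banach spaces. Such proofs rest on a functional calculus, which has no
counterpart for \eqref{eq:pb}. To our knowledge, it was open whether any scheme
has an order larger than $1/2$ on the whole nonlinear class, and the exact
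order of the standard higher order schemes was unknown.

We answer both questions. For every algebraically stable scheme that satisfies
the usual solvability condition and has order $p$ on the equation
$y'=\lambda y$, we prove that
\begin{equation}\label{eq:intro}
 \max_{0\le n\le N}|u^n-u(t_n)|\le C\,L\,T\,N^{-p/(p+1)},
\end{equation}
where $u^n$ is the approximation at time $t_n=nT/N$ and $C$ depends only on the
scheme. The exponent is $2/3$ for BDF2, $1-\frac1{2s}$ for the $s$-stage Radau
IIA scheme and $1-\frac1{2s+1}$ for the $s$-stage Gauss scheme. It is attained
by rotations of the plane. Thus nonlinearity causes no loss, and the stage
order plays no role.

Our starting point is the stability argument of \cite{BD}. There the exact
solution is regarded as the solution of a perturbed scheme. The two variational
inequalities are tested against each other, which removes the obstacle, and the
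result is summed by means of the BDF2 energy inequality. What remains is the
residual of the linear part, and for \eqref{eq:pb} that residual need not be
small. We therefore compare the scheme with time averages of the solution.
Two observations make this possible.
\begin{itemize}
\item An average of $u$ with respect to a probability density satisfies the
monotonicity inequality up to the time derivative of a variance. This defect is
too large to be estimated step by step, but its sum over the steps is small.
\item Each stage of the scheme may be given its own density, and the densities
can be chosen so that the linear stage equations hold exactly.
\end{itemize}
Averaging against a kernel of adjustable width is a device of Kuznetsov
\cite{Kuznetsov}. The defect of monotonicity under averaging appears in the
transportation formula of Burachik, Sagastiz\'abal and Svaiter \cite{BSS}.
Adding correction terms to a comparison solution goes back to Strang
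\cite{Strang}.

Section~\ref{sec:avg} studies the averages, and Section~\ref{sec:schemes}
describes the schemes. In Section~\ref{sec:error} we prove a stability estimate
and then \eqref{eq:intro}, together with a version for
$u_0\in\overline{D(\cA)}$. In Section~\ref{sec:model} a model problem is used
to show that the exponents are exact, and to determine the best exponent in
terms of the number of resolvent evaluations.

The analysis is restricted to uniform time steps. Since $C$ depends neither on
$H$ nor on $\cA$, the estimate holds uniformly for monotone discretizations in
space, as long as the corresponding quantities $L$ remain bounded.

\section{The exact solution and its averages}\label{sec:avg}

Let $N\ge1$, $\tau=T/N$ and $t_n=n\tau$. The resolvents
$J_\mu:=(I+\mu\cA)^{-1}$, $\mu>0$, are nonexpansive maps of $H$.

We first extend the solution to the real line. For $t>T$ we set $f(t)=f(T)$
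and continue $u$ as a solution. For $t<0$ we set $u(t)=u_0$ and let $f(t)$ be
the point of $\cA u_0$ closest to $f(0)$. Then $f$ is right-continuous on $\R$.
By \cite[Proposition 3.3]{Brezis}, $u$ is Lipschitz continuous and has a right
derivative $u'(t)$ at every point, and
\begin{equation}\label{eq:ext}
 f(t)-u'(t)\in\cA u(t),\qquad |u'(t)|\le L\quad(t\in\R),
 \qquad \Var(f;\R)=L .
\end{equation}
By monotonicity, if $Y,g,\zeta\in H$ satisfy $g-\zeta\in\cA Y$, then
\begin{equation}\label{eq:mono}
 \ip{\zeta-u'(t)}{Y-u(t)}\le |g-f(t)|\,|Y-u(t)|\qquad\text{for all }t\in\R .
\end{equation}

For $\eps\ge\tau$ consider the probability density and the average
$$
 \rho(\sigma):=\frac1{\pi\eps\cosh(\sigma/\eps)},\qquad
 w(t):=\int_\R\rho(\sigma)\,u(t+\sigma)\dd\sigma .
$$
Every derivative of $1/\cosh$ is the product of $1/\cosh$ and a polynomial in
$\tanh$. Hence, for all $j\ge0$,
\begin{equation}\label{eq:rho}
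 |\rho^{(j)}|\le C_j\,\eps^{-j}\rho,\qquad
 \int_\R|\sigma|^j\rho(\sigma)\dd\sigma\le C_j\,\eps^j .
\end{equation}
Given a real polynomial $P$ with $P(0)=1$, let
$\rho_P:=P(-\tau\partial_\sigma)\rho$ and
\begin{align*}
 w_P(t)&:=P(\tau\partial_t)w(t)=\int_\R\rho_P(\sigma)\,u(t+\sigma)\dd\sigma,\\
 v_P(t)&:=\int_\R\rho_P(\sigma)\,|u(t+\sigma)-w_P(t)|^2\dd\sigma .
\end{align*}

\begin{lemma}\label{lem:avg}
The following assertions hold, with constants depending only on $P$ and $j$.

$(i)$ We have $\int\rho_P=1$ and $|\rho_P^{(j)}|\le C\eps^{-j}\rho$ for
$j\ge0$. There is $\lambda_P\ge1$ such that $\rho_P\ge0$ whenever
$\eps\ge\lambda_P\tau$.

$(ii)$ The functions $w_P$ and $v_P$ are smooth, and on $\R$
$$
 |w_P-u|\le CL\eps,\qquad |w_P^{(j)}|\le CL\eps^{1-j}\quad(j\ge1),\qquad
 |v_P^{(j)}|\le CL^2\eps^{2-j}\quad(j\ge0).
$$

$(iii)$ If $\eps\ge\lambda_P\tau$ and $g-\zeta\in\cA Y$, then for all $t\in\R$
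\begin{multline}\label{eq:key}
 2\ip{\zeta-w_P'(t)}{Y-w_P(t)}\\
 \le -v_P'(t)+2\int_\R\rho_P(\sigma)\,|g-f(t+\sigma)|\,|Y-u(t+\sigma)|\dd\sigma .
\end{multline}
\end{lemma}

\begin{proof}
$(i)$ The function $\rho_P-\rho$ is a linear combination of the functions
$\tau^k\rho^{(k)}$, $k\ge1$, which have integral zero. By \eqref{eq:rho} and
$\tau\le\eps$ we get the derivative bounds, and also
$|\rho_P-\rho|\le C(\tau/\eps)\rho$. The latter gives the positivity.

$(ii)$ We have $|w_P-u|\le L\int|\rho_P(\sigma)||\sigma|\dd\sigma$ and
$$
 w_P^{(j)}(t)=(-1)^{j-1}\int_\R\rho_P^{(j-1)}(\sigma)\,u'(t+\sigma)\dd\sigma ,
$$
which gives the first two bounds. Since $\rho_P$ has integral one,
$$
 v_P(t)=\frac12\iint\rho_P(a-t)\,\rho_P(b-t)\,|u(a)-u(b)|^2\dd a\dd b .
$$
Differentiating under the integral sign and using $(i)$, we obtain
$$
 |v_P^{(j)}(t)|\le C\eps^{-j}L^2\iint\rho(a)\rho(b)\,|a-b|^2\dd a\dd b
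 \le CL^2\eps^{2-j}.
$$

$(iii)$ Write \eqref{eq:mono} at time $t+\sigma$ and integrate against
$\rho_P\ge0$. The means of $u(t+\cdot)$ and $u'(t+\cdot)$ are $w_P(t)$ and
$w_P'(t)$. Hence the integral of the left-hand side equals
$$
 \ip{\zeta-w_P'(t)}{Y-w_P(t)}
 +\int_\R\rho_P(\sigma)\ip{u'(t+\sigma)-w_P'(t)}{u(t+\sigma)-w_P(t)}\dd\sigma .
$$
The last integral is $\frac12v_P'(t)$, by the definition of $v_P$.
\end{proof}

\begin{rem}
The point $w_P(t)$ need not belong to $D(\cA)$. The pointwise bound
$|v_P'|\le CL^2\eps$ would only lead to an error of size $\sqrt\eps$. We shall
use instead that $v_P'$ is the derivative of a function of size $L^2\eps^2$.
\end{rem}

\section{BDF2 and Runge--Kutta schemes}\label{sec:schemes}

\subsection{BDF2 scheme}
Starting from $u^{-1}=u^0=u_0$, the BDF2 scheme for \eqref{eq:pb} reads
\begin{equation}\label{eq:bdf2}
 \frac{3u^{n+1}-4u^n+u^{n-1}}{2\tau}+\cA u^{n+1}\ni f(t_{n+1}),
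 \qquad 0\le n<N .
\end{equation}
Each step requires one evaluation of $J_{2\tau/3}$. The stability of the scheme
comes from the identity
\begin{equation}\label{eq:G}
 2\ip{3a-4b+c}{a}=|a|^2+|2a-b|^2-|b|^2-|2b-c|^2+|a-2b+c|^2 .
\end{equation}

\subsection{General linear schemes}
To treat multistep and Runge--Kutta schemes at the same time, we use the
formalism of Burrage and Butcher \cite{BB}. Real matrices act on tuples of
elements of $H$ in the natural way, and $\one$ denotes a vector of ones. For
$y\in H^k$ we write $|y|^2=\sum_i|y_i|^2$. For a symmetric positive definite
matrix $G=(g_{ij})$ we write $|y|_G^2=\sum_{i,j}g_{ij}\ip{y_i}{y_j}$.

A scheme with $r$ values and $s$ stages is given by real matrices
$\sA,\sB,\sU,\sV$. From $y^n\in H^r$ it determines $Y^n,Z^n\in H^s$ and
$y^{n+1}\in H^r$ by
\begin{subequations}\label{eq:glm}
\begin{gather}
 Y^n=\sU y^n+\sA Z^n,\qquad y^{n+1}=\sV y^n+\sB Z^n,\label{eq:lin}\\
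 \tau^{-1}Z_i^n+\cA Y_i^n\ni f_i^n,\qquad 1\le i\le s .\label{eq:incl}
\end{gather}
\end{subequations}
Here $f_i^n\in H$ are given approximations of the source term. Their quality is
measured by
$$
 \Gamma:=\tau\sum_{n=0}^{N-1}\max_i|f_i^n-f(t_n)| .
$$
If $f_i^n$ is any value of $f$ on $[t_n,t_{n+1}]$, or its mean on that
interval, then $\Gamma\le\tau L$. We make three assumptions on the matrices.

\medskip
\noindent{\bf Assumption (A1)} (algebraic stability).
We have $\sU\one=\one$ and $\sV\one=\one$. There are a symmetric positive
definite matrix $G$ and weights $b_i>0$ such that
\begin{equation}\label{eq:alg}
 |\sV y+\sB Z|_G^2\le|y|_G^2+2\sum_{i=1}^sb_i\ip{Z_i}{(\sU y+\sA Z)_i}
\end{equation}
for all $y\in\R^r$ and $Z\in\R^s$. By taking coordinates, \eqref{eq:alg} then
holds for $y\in H^r$ and $Z\in H^s$.

\medskip
\noindent{\bf Assumption (A2)} (solvability).
The matrix $\sA$ is invertible. There are a positive definite diagonal matrix
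$\sD$ and $\alpha>0$ such that $x^\top\sD\sA^{-1}x\ge\alpha\,x^\top\sD x$ for
all $x\in\R^s$.

\medskip
\noindent{\bf Assumption (A3)} (linear order $p\ge1$).
The number $1$ is an algebraically simple eigenvalue of $\sV$. The eigenvalue
$R(z)$ of $\sM(z):=\sV+z\sB(I-z\sA)^{-1}\sU$ with $R(0)=1$ satisfies
\begin{equation}\label{eq:order}
 R(z)=e^z\big(1+\kappa z^{p+1}+O(z^{p+2})\big)\quad\text{as }z\to0,
 \qquad\kappa\ne0 .
\end{equation}

\medskip
Under (A1) and (A3), $R(z)$ has an eigenvector $\hat\xi(z)$ which is analytic
near $0$, has real Taylor coefficients, and satisfies $\hat\xi(0)=\one$.

\begin{rem}[Multistep schemes]\label{rem:ms}
The scheme \eqref{eq:bdf2} corresponds to $y^n=(u^n,u^{n-1})$, $Y^n=u^{n+1}$,
$Z^n=\frac32u^{n+1}-2u^n+\frac12u^{n-1}$ and $\sA=\frac23$. By \eqref{eq:G},
(A1) holds with $|y|_G^2=|y_1|^2+|2y_1-y_2|^2$ and $b_1=2$. The equation
$(3-2z)R^2-4R+1=0$ gives $p=2$ and $\kappa=\frac13$.

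More generally, every consistent, irreducible, A-stable one-leg multistep
scheme satisfies (A1)--(A3), with $p\le2$ its classical order. Here (A1) is
Dahlquist's theorem that A-stability implies G-stability
\cite{Dahlquist}, \cite[Section V.6]{HW}. The BDF schemes of order three and
higher are not A-stable, so they are unstable already for linear monotone
operators.
\end{rem}

\begin{rem}[Runge--Kutta schemes]\label{rem:rk}
A Runge--Kutta scheme with matrix $\sA=(a_{ij})$ and weights $b_i$ corresponds
to $r=1$, $\sU=\one$, $\sV=1$ and $\sB=b^\top$, and $R$ is its stability
function. Assumption (A1) holds with $G=1$ when $b_i>0$ and the matrix
$(b_ia_{ij}+b_ja_{ji}-b_ib_j)$ is positive semidefinite. Assumption (A2) is the
classical condition for solvability of the stage equations \cite{CHS}. Both
hold for the Gauss schemes, where $p=2s$, and for the Radau IIA schemes, where
$p=2s-1$ \cite[Sections IV.5, IV.12 and IV.14]{HW}. They also hold, with $p=3$,
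for the diagonally implicit scheme
$$
 \sA=\begin{pmatrix}\gamma&0\\1-2\gamma&\gamma\end{pmatrix},\qquad
 b_1=b_2=\tfrac12,\qquad \gamma=\tfrac12+\tfrac{\sqrt3}6 ,
$$
which uses two resolvent evaluations per step.
\end{rem}

In the sequel, $C$ denotes constants that depend only on the scheme, unless
stated otherwise.

\begin{lemma}\label{lem:stage}
Assume (A1) and (A2).

$(i)$ There are $\mu>0$ and $q\in(0,1)$, depending only on the scheme, such
that the map
\begin{equation}\label{eq:iter}
 Y\mapsto J_{\mu\tau}\big(Y-\mu\sA^{-1}(Y-\sU y^n)+\mu\tau f^n\big),
\end{equation}
with $J_{\mu\tau}$ applied componentwise, is a $q$-contraction for
$|\cdot|_\sD$. The system \eqref{eq:glm} has a unique solution, and $Y^n$ is
the fixed point of this map.

$(ii)$ The map $y^n\mapsto y^{n+1}$ is nonexpansive for $|\cdot|_G$.

$(iii)$ The stages satisfy
$$
 |Y^n-\one u(t_n)|\le C\Big(|y^n-\one u(t_n)|+\tau L
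 +\tau\max_i|f_i^n-f(t_n)|\Big).
$$
\end{lemma}

\begin{proof}
$(i)$ By (A2), the operator norm satisfies
$\|I-\mu\sA^{-1}\|_\sD^2\le1-2\mu\alpha+\mu^2\|\sA^{-1}\|_\sD^2$, which is less
than one for small $\mu$. Since $\sD$ is diagonal, $J_{\mu\tau}$ is
nonexpansive for $|\cdot|_\sD$. The fixed point equation is equivalent to
\eqref{eq:incl} with $Z^n=\sA^{-1}(Y^n-\sU y^n)$.

$(ii)$ Apply \eqref{eq:alg} to the difference of two solutions. Each term of
the sum is nonpositive, by monotonicity.

$(iii)$ Let $x:=Y^n-\one u(t_n)$. Since $\sU\one=\one$, we have
$Z^n=\sA^{-1}x-\sA^{-1}\sU(y^n-\one u(t_n))$. By \eqref{eq:mono} and
\eqref{eq:ext},
$$
 \ip{Z_i^n}{x_i}\le\tau\big(L+|f_i^n-f(t_n)|\big)|x_i| .
$$
We multiply by $\sD_{ii}$ and sum over $i$. By (A2), the left-hand side is then
at least $\alpha|x|_\sD^2-C|y^n-\one u(t_n)|\,|x|$, and the claim follows.
\end{proof}

\section{Stability and error estimate}\label{sec:error}

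\subsection{Stability estimate}
Let $\xi(z)$ and $K(z)$ be vectors of real polynomials, with $r$ and $s$
components respectively, such that
\begin{equation}\label{eq:K}
 \xi(0)=\one,\qquad K(z)=\sU\xi(z)+z\sA K(z).
\end{equation}
Then $K(0)=\one$. Let $\eps\ge\tau\max_i\lambda_{K_i}$, so that all the
$\rho_{K_i}$ are probability densities. The comparison solution is defined by
\begin{equation}\label{eq:comp}
 \tilde y^n_j:=w_{\xi_j}(t_n),\qquad \tilde Y_i^n:=w_{K_i}(t_n),\qquad
 \tilde Z_i^n:=\tau w_{K_i}'(t_n).
\end{equation}
Replacing $z$ by $\tau\partial_t$ in \eqref{eq:K}, we see that it satisfies the
following perturbation of \eqref{eq:lin}:
\begin{equation}\label{eq:pert}
 \tilde Y^n=\sU\tilde y^n+\sA\tilde Z^n,\qquad
 \tilde y^{n+1}+d^n=\sV\tilde y^n+\sB\tilde Z^n .
\end{equation}
The second equation is the definition of the residual $d^n$. Inequality
\eqref{eq:key} will serve as a substitute for \eqref{eq:incl}. Its cumulated
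defect is
$$
 S:=\max_{1\le n\le N}\Big|\tau\sum_{k=0}^{n-1}v'(t_k)\Big|,
 \qquad\text{where }v:=\sum_{i=1}^sb_i\,v_{K_i}.
$$

\begin{prop}\label{prop:stab}
Assume (A1) and (A2). There is a constant $C$, depending only on the scheme and
on $\xi$ and $K$, such that
$$
 \max_{0\le n\le N}|y^n-\one u(t_n)|\le
 C\Big(|y^0-\one u_0|+\Gamma+L\eps+\sum_{n=0}^{N-1}|d^n|+S^{1/2}\Big).
$$
\end{prop}

\begin{proof}
Let $e^n:=y^n-\tilde y^n$ and $E:=\max_{0\le n\le N}|e^n|_G$. By
Lemma~\ref{lem:avg}$(ii)$,
\begin{equation}\label{eq:close}
 |\tilde y^n-\one u(t_n)|\le CL\eps ,
\end{equation}
so it is enough to bound $E$.

We subtract \eqref{eq:pert} from \eqref{eq:lin} and apply \eqref{eq:alg}:
$$
 |e^{n+1}-d^n|_G^2\le|e^n|_G^2
 +2\sum_ib_i\ip{Z_i^n-\tilde Z_i^n}{Y_i^n-\tilde Y_i^n}.
$$
The left-hand side is at least $|e^{n+1}|_G^2-2E|d^n|_G$. On the right-hand
side we use \eqref{eq:key} with $P=K_i$, $Y=Y_i^n$, $\zeta=Z_i^n/\tau$ and
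$g=f_i^n$. This gives
\begin{equation}\label{eq:step}
 |e^{n+1}|_G^2\le|e^n|_G^2+2E|d^n|_G-\tau v'(t_n)+2\tau\sum_ib_iF_i^n,
\end{equation}
where
$$
 F_i^n:=\int_\R\rho_{K_i}(\sigma)\,|f_i^n-f(t_n+\sigma)|\,
 |Y_i^n-u(t_n+\sigma)|\dd\sigma .
$$

We estimate the two factors in $F_i^n$. By Lemma~\ref{lem:stage}$(iii)$,
\eqref{eq:close} and $\tau\le\eps$,
$$
 |Y_i^n-u(t_n+\sigma)|\le C(E+\Gamma+L\eps)+L|\sigma| .
$$
For fixed $\sigma$, consider the intervals with endpoints $t_n$ and
$t_n+\sigma$, open on the left and closed on the right. They cover each point
of $\R$ at most $|\sigma|/\tau+1$ times. Since $f$ is right-continuous and
$\Var(f;\R)=L$, it follows that
$$
 \tau\sum_{n=0}^{N-1}|f_i^n-f(t_n+\sigma)|\le\Gamma+(|\sigma|+\tau)L .
$$
Using $\rho_{K_i}\le C\rho$ and the moment bounds in \eqref{eq:rho}, we deduce
$$
 \tau\sum_{n=0}^{N-1}F_i^n\le C(\Gamma+L\eps)(E+\Gamma+L\eps).
$$

Summing \eqref{eq:step} up to an index where the maximum $E$ is attained, we
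obtain
$$
 E^2\le|e^0|_G^2+2E\sum_{n=0}^{N-1}|d^n|_G+S
 +C(\Gamma+L\eps)(E+\Gamma+L\eps).
$$
Young's inequality and \eqref{eq:close} conclude the proof.
\end{proof}

\subsection{Error estimate}
The quantities $d^n$ and $S$ involve only smooth functions. Both will be
estimated by the following lemma.

\begin{lemma}\label{lem:taylor}
Let $P$ and $Q$ be real polynomials with $P(z)-e^zQ(z)=O(z^{p+1})$ as $z\to0$.
Let $g$ be a smooth function from $\R$ to a Hilbert space such that
$\sup|g^{(j)}|\le\Lambda\eps^{-j}$ for
$p+1\le j\le\max(p+1,\deg P,\deg Q)$. If $\tau\le\eps$, then
$$
 \big|P(\tau\partial_t)g(t)-Q(\tau\partial_t)g(t+\tau)\big|
 \le C\Lambda(\tau/\eps)^{p+1},
$$
where $C$ depends only on $P$, $Q$ and $p$.
\end{lemma}

\begin{proof}
Monomials of degree $k>p$ contribute at most $C\Lambda(\tau/\eps)^k$. For
$k\le p$, Taylor's formula gives
$$
 \Big|\tau^kg^{(k)}(t+\tau)-\sum_{j=k}^p\frac{\tau^jg^{(j)}(t)}{(j-k)!}\Big|
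 \le\Lambda(\tau/\eps)^{p+1}.
$$
After this substitution, the coefficient of $\tau^jg^{(j)}(t)$, $j\le p$, is
the coefficient of $z^j$ in $P(z)-e^zQ(z)$, which is zero.
\end{proof}

\begin{theorem}[error estimate]\label{thm:main}
Assume that the scheme \eqref{eq:glm} satisfies (A1), (A2) and (A3). There is a
constant $C$, depending only on the scheme, with the following property. For
every real Hilbert space $H$, every maximal monotone operator $\cA$, all data
$u_0,f$ as in \eqref{eq:L}, all $y^0\in H^r$, and all $T>0$ and $N\ge1$,
\begin{equation}\label{eq:main}
 \max_{0\le n\le N}|y^n-\one u(t_n)|\le
 C\Big(|y^0-\one u_0|+\Gamma+L\,T\,N^{-p/(p+1)}\Big).
\end{equation}
\end{theorem}

Taking $y^0=\one u_0$ and $\Gamma\le\tau L$ gives \eqref{eq:intro}. In
particular, by Remark~\ref{rem:ms}, the BDF2 scheme \eqref{eq:bdf2} satisfies
$$
 \max_{0\le n\le N}|u^n-u(t_n)|\le C\,L\,T^{1/3}\tau^{2/3}
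$$
with an absolute constant $C$. The exponents for the schemes of
Section~\ref{sec:schemes} are collected in Table~\ref{tab}.

\begin{table}[!hbtp]
\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Scheme & linear order $p$ & exact order for \eqref{eq:pb}\\
\hline\hline
Implicit Euler (known) & $1$ & $1/2$\\
BDF2, implicit midpoint & $2$ & $2/3$\\
Two-stage scheme of Remark~\ref{rem:rk} & $3$ & $3/4$\\
Radau IIA, $s$ stages & $2s-1$ & $(2s-1)/(2s)$\\
Gauss, $s$ stages & $2s$ & $2s/(2s+1)$\\
\hline
\end{tabular}
\end{center}
\caption{\label{tab}Orders given by Theorem~\ref{thm:main} and
Proposition~\ref{prop:sharp}.}
\end{table}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first choose the polynomials. Let $\xi_0$ be the Taylor polynomial of degree
$p$ of the eigenvector $\hat\xi$, and set
$$
 \xi(z):=\det(I-z\sA)\,\xi_0(z),\qquad K(z):=(I-z\sA)^{-1}\sU\xi(z).
$$
By Cramer's rule $K$ is a polynomial, and \eqref{eq:K} holds. The vector
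$$
 \xi^+(z):=\sV\xi(z)+z\sB K(z)=\sM(z)\xi(z)
$$
is also a polynomial. From $\sM\hat\xi=R\hat\xi$ and \eqref{eq:order} we get
\begin{equation}\label{eq:xi}
 \xi^+(z)-e^z\xi(z)=O(z^{p+1}).
\end{equation}
These polynomials depend only on the scheme. We now take
$$
 \eps:=\lambda\,\tau\,N^{1/(p+1)}=\lambda\,T\,N^{-p/(p+1)},\qquad
 \lambda:=\max_i\lambda_{K_i}\ge1 .
$$
Then Proposition~\ref{prop:stab} applies, and $(\tau/\eps)^{p+1}\le1/N$.

By \eqref{eq:comp} and \eqref{eq:pert},
$$
 d^n=\xi^+(\tau\partial_t)w(t_n)-\xi(\tau\partial_t)w(t_n+\tau).
$$
In view of \eqref{eq:xi} and Lemma~\ref{lem:avg}$(ii)$, we may apply
Lemma~\ref{lem:taylor} to each component, with $g=w$ and $\Lambda=CL\eps$. This
gives $|d^n|\le CL\eps/N$, and therefore
\begin{equation}\label{eq:dn}
 \sum_{n=0}^{N-1}|d^n|\le CL\eps .
\end{equation}

To bound $S$ we use an Euler--Maclaurin argument. Let $\beta$ be the Taylor
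polynomial of degree $p$ of $z/(e^z-1)$, so that
$z+\beta(z)-e^z\beta(z)=O(z^{p+1})$, and put $V:=\beta(\tau\partial_t)v$. By
Lemma~\ref{lem:avg}$(ii)$ we have $|V|\le CL^2\eps^2$.
Lemma~\ref{lem:taylor}, with $g=v$ and $\Lambda=CL^2\eps^2$, gives
$$
 \big|\tau v'(t_k)-V(t_{k+1})+V(t_k)\big|\le CL^2\eps^2/N .
$$
The terms in $V$ telescope, so that
\begin{equation}\label{eq:S}
 S\le2\sup|V|+CL^2\eps^2\le CL^2\eps^2 .
\end{equation}
Inserting \eqref{eq:dn} and \eqref{eq:S} into Proposition~\ref{prop:stab}
yields \eqref{eq:main}.
\end{proof}

\begin{rem}
If the values $w(t_n+c_i\tau)$, with $c=\sA\one$, were used as comparison
stages for a Runge--Kutta scheme, the residual would be governed by the stage
order. The densities $\rho_{K_i}$ remove this limitation. Their positivity is
the reason for choosing a kernel that dominates its own derivatives.
\end{rem}

The estimate extends to all initial data of the semigroup generated by $-\cA$.

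\begin{cor}\label{cor:rough}
Assume (A1)--(A3). Let $f=0$, $f_i^n=0$, $u_0\in\overline{D(\cA)}$ and
$y^0=\one u_0$, and let $u$ be the semigroup solution. Then
$$
 \max_{0\le n\le N}|y^n-\one u(t_n)|\le C\,|u_0-J_\delta u_0|,\qquad
 \delta:=T\,N^{-p/(p+1)} .
$$
In particular the scheme converges for every such $u_0$.
\end{cor}

\begin{proof}
Let $\hat u_0:=J_\delta u_0$. Then $(u_0-\hat u_0)/\delta\in\cA\hat u_0$, so
the datum $\hat u_0$ has $L\le|u_0-\hat u_0|/\delta$. We apply
Theorem~\ref{thm:main} to $\hat u_0$, and use that the semigroup and the scheme
are both nonexpansive (Lemma~\ref{lem:stage}$(ii)$). Finally,
$J_\delta u_0\to u_0$ as $\delta\to0$ for $u_0\in\overline{D(\cA)}$
\cite[Chapter II]{Brezis}.
\end{proof}

\section{Optimality on a model problem}\label{sec:model}

In this section $f=0$ and $f_i^n=0$. The lower bounds come from the classical
example of a rotation. We regard $H=\mathbb C$ as a real Hilbert space and
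take, for $\omega>0$,
\begin{equation}\label{eq:model}
 \cA u=-\mathrm i\omega u,\qquad u_0=1/\omega .
\end{equation}
The operator is maximal monotone, $L=1$, and
$u(t)=e^{\mathrm i\omega t}/\omega$.

\subsection{Exact order of each scheme}

\begin{prop}\label{prop:sharp}
Assume (A1)--(A3) and let $y^0=\one u_0$. There are $c>0$ and $N_0$, depending
only on the scheme, such that for every $N\ge N_0$ one of the problems
\eqref{eq:model} satisfies
$$
 |y_j^N-u(T)|\ge c\,T\,N^{-p/(p+1)},\qquad 1\le j\le r .
$$
\end{prop}

\begin{proof}
Choose $\omega$ so that
$z:=\mathrm i\omega\tau=\mathrm i\,(|\kappa|N)^{-1/(p+1)}$. The scheme reads
$y^{n+1}=\sM(z)y^n$. By Lemma~\ref{lem:stage}$(ii)$ we have
$\|\sM(z)\|_G\le1$, and hence $|R(z)|\le1$. Since $\one=\hat\xi(z)+O(|z|)$,
$$
 \omega\,y^N=\sM(z)^N\one=R(z)^N\one+O(|z|).
$$
The number $\zeta:=N\kappa z^{p+1}$ has modulus one and does not depend on $N$.
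By \eqref{eq:order}, $e^{-Nz}R(z)^N\to e^\zeta$ as $N\to\infty$. As
$\omega\,u(T)=e^{Nz}$, we obtain
$$
 \omega\,|y_j^N-u(T)|\to|e^\zeta-1|>0 .
$$
It remains to note that $1/\omega=|\kappa|^{1/(p+1)}\,T\,N^{-p/(p+1)}$.
\end{proof}

\begin{rem}
The exponent cannot be improved for a fixed problem either. Take the Hilbert
sum of the above problems for $N=2^k$, $k\ge1$, and divide the $k$-th initial
value by $k$. The resulting operator is skew-adjoint and $L$ is finite. For all
large $N=2^k$, the error is at least $cTN^{-p/(p+1)}/\log N$.
\end{rem}

\subsection{Number of resolvent evaluations}
Gauss and Radau schemes require the solution of coupled systems. We now check
that the gain over the implicit Euler scheme persists when this cost is
counted. By a \emph{resolvent algorithm of length $m$} we mean a recursion
$$
 x_0=u_0,\qquad x_k=J_{\mu_k}\Big(\sum_{j<k}\alpha_{kj}x_j\Big)\quad(1\le k\le m),
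 \qquad \bar x=\sum_{j\le m}\alpha_jx_j ,
$$
with output $\bar x$. The numbers $\mu_k>0$ and $\alpha_{kj},\alpha_j\in\R$ may
depend on $T$ and $m$, but not on $\cA$ or $u_0$. Let $\mathcal E(m)$ be the
infimum, over these algorithms, of the supremum of $|\bar x-u(T)|$ over all
$H$, $\cA$ and $u_0$ with $L\le1$. The implicit Euler scheme shows that
$\mathcal E(m)\le CTm^{-1/2}$.

\begin{theorem}\label{thm:cost}
For every $\eta>0$ there is a constant $C_\eta$ such that, for all $m\ge1$,
$$
 \frac{T}{2\pi(m+1)}\le\mathcal E(m)\le C_\eta\,T\,m^{-1+\eta}.
$$
\end{theorem}

\begin{proof}
For the upper bound we use the Radau IIA scheme with $s$ stages, where $s$ is
chosen so that $1/(p+1)=1/(2s)<\eta$. Let $N\ge2$, and let $y^n$ be the exact
iterates of the scheme, with $y^0=u_0$. Let $\ell$ be the least integer with
$q^\ell\le1/N$, where $q$ is given by Lemma~\ref{lem:stage}$(i)$.

We define inexact iterates $\hat y^n$, starting from $\hat y^0=u_0$. Given
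$\hat y^n$, apply the map \eqref{eq:iter}, with $\hat y^n$ in place of $y^n$,
$\ell$ times to the vector $\one\hat y^n$. Call the result $\hat Y$, and set
$$\hat y^{n+1}:=\hat y^n+b^\top\sA^{-1}(\hat Y-\one\hat y^n).$$
This is a resolvent algorithm of length $s\ell N\le CN\log N$.

Let $Y$ be the exact stage vector issued from $\hat y^n$. By
Lemma~\ref{lem:stage}$(i)$ and $(iii)$,
$$
 |\hat Y-Y|\le Cq^\ell\,|Y-\one\hat y^n|
 \le\frac CN\big(|\hat y^n-u(t_n)|+\tau L\big).
$$
Put $\Delta_n:=|\hat y^n-y^n|$. By Lemma~\ref{lem:stage}$(ii)$ and
Theorem~\ref{thm:main},
$$
 \Delta_{n+1}\le\Delta_n+\frac CN\big(\Delta_n+LTN^{-p/(p+1)}\big),
 \qquad\Delta_0=0 .
$$
Hence $\Delta_N\le CLTN^{-p/(p+1)}$, and the same bound holds for
$|\hat y^N-u(T)|$. For large $m$ we can take $N\ge cm/\log m$, which gives the
claim. For the finitely many remaining values of $m$, the output $u_0$ has
error at most $LT$.

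For the lower bound, apply any resolvent algorithm to \eqref{eq:model}. Then
$J_\mu$ is multiplication by $(1-\mathrm i\mu\omega)^{-1}$. By induction on $k$,
$$
 \omega\,\bar x=\frac{P(\mathrm i\omega)}{Q(\mathrm i\omega)},\qquad
 Q(z)=\prod_{k=1}^m(1-\mu_kz),
$$
where $P$ is a polynomial of degree at most $m$ that does not depend on
$\omega$. The real part of $\omega\bar x$ therefore has the sign of
$\operatorname{Re}\big(P(\mathrm i\omega)\overline{Q(\mathrm i\omega)}\big)$,
which is a real polynomial in $\omega$ of degree at most $2m$. Such a
polynomial cannot have the strict sign $(-1)^j$ at all the points
$\omega_j=j\pi/T$, $1\le j\le2m+2$. For $\omega=\omega_j$ we have
$\omega u(T)=(-1)^j$. Hence, for at least one $j$,
$$
 |\bar x-u(T)|\ge\frac1{\omega_j}\ge\frac T{2\pi(m+1)} .\qedhere
$$
\end{proof}

\begin{rem}
Theorem~\ref{thm:cost} shows that $\mathcal E(m)=T\,m^{-1+o(1)}$. We do not
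know whether the endpoint bound $\mathcal E(m)=O(T/m)$ holds.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BD}
O.~Bokanowski and K.~Debrabant.
Backward differentiation formula finite difference schemes for diffusion
equations with an obstacle term.
{\em IMA J. Numer. Anal.}, 41:900--934, 2021. arXiv:1802.05681.

\bibitem{Brenier}
Y.~Brenier.
$L^2$ formulation of multidimensional scalar conservation laws.
{\em Arch. Ration. Mech. Anal.}, 193:1--19, 2009.

\bibitem{BT}
P.~Brenner and V.~Thom\'ee.
On rational approximations of semigroups.
{\em SIAM J. Numer. Anal.}, 16:683--694, 1979.

\bibitem{Brezis}
H.~Brezis.
{\em Op\'erateurs maximaux monotones et semi-groupes de contractions dans les
espaces de Hilbert}. North-Holland, Amsterdam, 1973.

\bibitem{BSS}
R.~S. Burachik, C.~A. Sagastiz\'abal, and B.~F. Svaiter.
$\eps$-enlargements of maximal monotone operators: theory and applications.
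In {\em Reformulation: Nonsmooth, Piecewise Smooth, Semismooth and Smoothing
Methods}, pages 25--43. Kluwer, Dordrecht, 1999.

\bibitem{BB}
K.~Burrage and J.~C. Butcher.
Non-linear stability of a general class of differential equation methods.
{\em BIT}, 20:185--203, 1980.

\bibitem{CL}
M.~G. Crandall and T.~M. Liggett.
Generation of semi-groups of nonlinear transformations on general Banach
spaces. {\em Amer. J. Math.}, 93:265--298, 1971.

\bibitem{CHS}
M.~Crouzeix, W.~H. Hundsdorfer, and M.~N. Spijker.
On the existence of solutions to the algebraic equations in implicit
Runge--Kutta methods. {\em BIT}, 23:84--91, 1983.

\bibitem{Dahlquist}
G.~Dahlquist.
G-stability is equivalent to A-stability. {\em BIT}, 18:384--401, 1978.

\bibitem{Emmrich}
E.~Emmrich.
Two-step BDF time discretisation of nonlinear evolution problems governed by
monotone operators with strongly continuous perturbations.
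{\em Comput. Methods Appl. Math.}, 9:37--62, 2009.

\bibitem{ET}
E.~Emmrich and M.~Thalhammer.
Stiffly accurate Runge--Kutta methods for nonlinear evolution problems governed
by a monotone operator. {\em Math. Comp.}, 79:785--806, 2010.

\bibitem{FSU}
R.~Frank, J.~Schneid, and C.~W. Ueberhuber.
The concept of B-convergence.
{\em SIAM J. Numer. Anal.}, 18:753--780, 1981.

\bibitem{HW}
E.~Hairer and G.~Wanner.
{\em Solving Ordinary Differential Equations II}.
Springer, Berlin, second edition, 1996.

\bibitem{HansenMS}
E.~Hansen.
Convergence of multistep time discretizations of nonlinear dissipative
evolution equations. {\em SIAM J. Numer. Anal.}, 44:55--65, 2006.

\bibitem{HansenRK}
E.~Hansen.
Runge--Kutta time discretizations of nonlinear dissipative evolution equations.
{\em Math. Comp.}, 75:631--640, 2006.

\bibitem{Kuznetsov}
N.~N. Kuznetsov.
Accuracy of some approximate methods for computing the weak solutions of a
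first-order quasi-linear equation.
{\em USSR Comput. Math. Math. Phys.}, 16:105--119, 1976.

\bibitem{MP}
D.~Matthes and S.~Plazotta.
A variational formulation of the BDF2 method for metric gradient flows.
{\em ESAIM Math. Model. Numer. Anal.}, 53:145--172, 2019.

\bibitem{NSV}
R.~H. Nochetto, G.~Savar\'e, and C.~Verdi.
A posteriori error estimates for variable time-step discretizations of
nonlinear evolution equations.
{\em Comm. Pure Appl. Math.}, 53:525--589, 2000.

\bibitem{Rulla}
J.~Rulla.
Error analysis for implicit approximations to solutions to Cauchy problems.
{\em SIAM J. Numer. Anal.}, 33:68--87, 1996.

\bibitem{Strang}
G.~Strang.
Accurate partial difference methods II. Non-linear problems.
{\em Numer. Math.}, 6:37--46, 1964.

\bibitem{Yousept}
I.~Yousept.
Hyperbolic Maxwell variational inequalities for Bean's critical-state model in
type-II superconductivity. {\em SIAM J. Numer. Anal.}, 55:2444--2464, 2017.

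\end{thebibliography}
\end{document}
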